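\documentclass{amsart}
\usepackage{amssymb,amsmath,mathtools,a4wide}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\BS}{\nabla^\perp\Delta^{-1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}

\begin{document}

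\title[Exponential mixing with steady forcing]{Exponential mixing by the deterministic Navier--Stokes equations with steady forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a passive scalar advected by the two-dimensional Navier--Stokes equations with a time-independent force and no noise. For an open set of forces, and for almost every initial velocity in an open set of flows with nonzero mean, we prove that the solution mixes all scalars exponentially fast, with constants independent of the diffusivity. The same solutions enhance dissipation on the optimal time scale and have a positive Lagrangian Lyapunov exponent. The proof rests on two abstract results. Negative-regularity mixing survives when noise is replaced by a strongly expanding deterministic variable, and a steady force can prescribe the dynamics of the fluid and the motion of its particles at the same time.
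\end{abstract}
\maketitle

\section{Introduction}

We consider a mean-zero scalar $\theta^\kappa_t$, with diffusivity $\kappa\geq0$, carried by a viscous fluid on $\T^2=(\R/2\pi\Z)^2$:
\begin{align}
&\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+f,\qquad \nabla\cdot u=0,\label{eq:NS}\\
&\partial_t\theta^\kappa+u\cdot\nabla\theta^\kappa=\kappa\Delta\theta^\kappa.\label{eq:AD}
\end{align}
The question is whether the fluid mixes the scalar exponentially fast, in the sense that
\begin{equation}\label{eq:mix}
\|\theta^\kappa_t\|_{H^{-1}}\leq De^{-\gamma t}\|\theta_0\|_{H^1}.
\end{equation}
When $f$ is white noise in time, the answer is positive under suitable nondegeneracy conditions \cite{BBPS21,BBPS22b,CR26}. Bedrossian, Flynn and Punshon-Smith \cite{BFPS24} found the sharper \emph{negative-regularity} estimate
\begin{equation}\label{eq:neg}
\E\|\theta_t\|_{H^{-\delta}}\leq Ce^{-\gamma t}\|\theta_0\|_{H^{-\delta}}.
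\end{equation}
Agresti, Cooperman and Flynn \cite{ACF26} showed that \eqref{eq:neg} is stable under perturbation, and used this to replace white noise by a slight mollification of it.

In all of these works the force supplies new randomness at all times. A steadily driven fluid has no such supply, and any disorder has to come from its own instability. Here we prove that \eqref{eq:mix} holds robustly in that setting.

\subsection{Illustration of the main results}
From now on $f=f(x)$ is time-independent, divergence-free and of mean zero. The mean velocity $\bar u$ is then conserved. We take forces in $H^4$ and divergence-free initial velocities in $H^5$, and we write $\varphi_t$ for the flow map of $u$.

\subsubsection{Mixing without noise}
\begin{theorem}\label{thm:main}
Let $\nu>0$. There are $\gamma>0$, a nonempty open set $\mathcal F$ of forces and a nonempty open set $\mathcal U$ of initial velocities with the following property. For every $f\in\mathcal F$ and almost every $u_0\in\mathcal U$, the solution of \eqref{eq:NS} is bounded in $H^5$, and there is $D=D(f,u_0)<\infty$ such that:
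\begin{enumerate}
\item[(i)] estimate \eqref{eq:mix} holds for all $t\geq0$, all $\kappa\geq0$ and all mean-zero $\theta_0\in H^1$;
\item[(ii)] $\|\theta^\kappa_t\|_{L^2}\leq D(1+\kappa^{-1/2})e^{-\gamma t}\|\theta_0\|_{L^2}$ for all $t\geq0$, $\kappa>0$ and mean-zero $\theta_0\in L^2$;
\item[(iii)] $\liminf_{t\to\infty}t^{-1}\log|\nabla\varphi_t(x)|\geq\gamma$ for almost every $x\in\T^2$.
\end{enumerate}
\end{theorem}

``Almost every'' has the following meaning. There is a nonempty open subset $\mathcal C$ of the mean-zero velocities such that the exceptional set, which is Borel, meets each line with direction in $\mathcal C$ in a Lebesgue null set. It is therefore null for every nondegenerate Gaussian measure: such a measure has a Cameron--Martin vector in $\mathcal C$, and its conditional laws along that vector have densities.

Since $\mathcal F$ is open, it contains trigonometric polynomials. A single constant $D$ serves all diffusivities. By (ii) the dissipation time is $O(|\log\kappa|)$, which is the best possible order for a Lipschitz velocity \cite{MD18}.

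\begin{remark}\label{rem:scope}
The velocities in $\mathcal U$ have nonzero mean. With $\nu=1$, the construction works near the mean velocity $(V,0)$ for every sufficiently large $V$. After rescaling, for every sufficiently small $\nu$ one can take $\bar u$ near $(1,0)$ and $\mathcal F$ centered at a smooth force of size $O(\sqrt\nu)$ in each $C^k$.
\end{remark}

\subsubsection{Negative-regularity mixing}
We deduce Theorem \ref{thm:main} from a version of \eqref{eq:neg} in which the expectation is replaced by an integral over one coordinate of the initial velocity.

\begin{theorem}\label{thm:annealed}
Let $\delta=1/20$. The sets $\mathcal F,\mathcal U,\mathcal C$ can be chosen so that, for some $C,\gamma_0,\kappa_0>0$,
\[
\int_{\{r\,:\,u_0+rv\in\mathcal U\}}\|\theta^\kappa_t[u_0+rv]\|^2_{H^{-\delta}}\dif r\leq Ce^{-\gamma_0t}\|\theta_0\|^2_{H^{-\delta}}
\]
for all $f\in\mathcal F$, $u_0\in\mathcal U$, $v\in\mathcal C$, $\kappa\in[0,\kappa_0]$, $t\geq0$ and mean-zero $\theta_0\in H^{-\delta}$. The brackets indicate the initial velocity.
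\end{theorem}

\subsubsection{The mechanism}
The force maintains a fast, slightly wavy stream whose particle motion is exactly conjugate to a translation. This stream does not stir, but it feeds energy to disturbances, and its shape determines how they evolve. We make the disturbances multiply an angle repeatedly by a large integer, and drive two alternating shears whose phases are read from that angle.

The main difficulty is that the instability of the fluid must be much stronger than the stretching of fluid elements, although one velocity field produces both. Our two abstract results separate the issues:
\begin{itemize}
\item Theorem \ref{thm:expanding} shows that a sufficiently expanding variable can replace the noise in \eqref{eq:neg}.
\item Theorem \ref{thm:realization} realizes a prescribed finite-dimensional system in \eqref{eq:NS}, \emph{together with a prescribed motion of the particles}.
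\end{itemize}

\subsection{Background}
\subsubsection{Dynamical systems}
Exponential mixing for random volume-preserving maps was developed in \cite{DKK04,BCZG23,DD24}. The alternating shears that we use are those of Pierrehumbert \cite{Pie94}. Using curves in an unstable cone as a source of randomness is a standard device, for which we refer to Dolgopyat \cite{Dol04}. Berger and Carrasco \cite{BC14} drove the standard map by a strongly hyperbolic base to obtain nonzero exponents. Our model for the base is a variant of Kuznetsov's alternately excited oscillators \cite{Kuz05}.

\subsubsection{Deterministic and stochastic fluids}
For the stochastic Navier--Stokes equations, the analogues of (i)--(iii) are due to Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS21,BBPS22a,BBPS22b}. Cooperman and Rowan \cite{CR26} proved mixing with degenerate noise.

The deterministic exponential mixers in the literature are prescribed velocity fields. They include the constructions of \cite{ACM19,EZ19}, the time-periodic Lipschitz shears of \cite{ELM25,LM26}, and the smooth steady flow on $\T^3$ of Jiang and Zhang \cite{JZ26}. A prescribed field solves \eqref{eq:NS} with the force that it defines, but this gives no information about nearby forces. In two dimensions, a steady mean-zero field conserves its stream function and does not mix.

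Chaos of the velocity itself is a different question. A transverse homoclinic orbit for Kolmogorov forcing is established in \cite{NSC26}. The realization of vector fields in parabolic equations goes back to Pol\'a\v cik \cite{Pol91}. It was carried out for convection models by Vakulenko \cite{Vak15,Vak19}, and for the Euler equations on high-dimensional manifolds by Torres de Lizaur \cite{TdL21}.

\subsubsection{Relationship with other works and future directions}
We take two ideas from \cite{ACF26}: the comparison of $C^1$-close maps in $H^{-\delta}$, and the treatment of diffusion as a small random translation. The results of that paper concern Markov chains. Here each past flow map depends on the same variable that determines the future, and this dependence has to be controlled.

In Section \ref{sec:realization}, the use of triads as gates recalls Tao's quadratic circuits \cite{Tao16}. The diagonal commutators are those that Bedrossian and Punshon-Smith \cite{BPS24} used for Galerkin truncations, and the resonant averaging follows the theory of rotating fluids \cite{BMN99}.

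Our forces are specially designed, and we do not claim that they are generic. We do not treat steady forcing with zero mean velocity, nor a given force such as Kolmogorov's.

\medskip\noindent{\bf Notation.}
The torus carries normalized Lebesgue measure, $e_k=e^{ik\cdot x}$, $k^\perp=(-k_2,k_1)$ and $k\times p=k^\perp\cdot p$. The space $H^\alpha_0$ consists of mean-zero distributions, with $\|\theta\|_{H^\alpha}^2=\sum|k|^{2\alpha}|\theta_k|^2$. We write $\mathbf e=(1,0)$ and $\delta=1/20$. Rescaling time and velocity, we assume $\nu=1$.

\section{Preliminaries}
\subsection{Flow maps}
For an area-preserving diffeomorphism $\varphi$ of $\T^2$, set $\varphi_*\theta=\theta\circ\varphi^{-1}$. Then
\begin{equation}\label{eq:comp}
\|\varphi_*\theta\|_{H^{-\alpha}}\leq\|\nabla\varphi\|_{L^\infty}^\alpha\|\theta\|_{H^{-\alpha}},\qquad \alpha\in[0,1],\quad\theta\in H_0^{-\alpha}.
\end{equation}
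This is clear for $\alpha=0$, is dual to the chain rule for $\alpha=1$, and follows in general by interpolation; compare \cite[Lemma 4.1]{ACF26}.

For a map defined near a set $G$, the $C^k(G)$ norm is the supremum over $G$ of its derivatives up to order $k$. Maps into a torus are compared through their lifts. A \emph{complex neighborhood} of a subset of a real Hilbert space is its $r$-neighborhood in the complexification, for some $r>0$.

\begin{lemma}\label{lem:flows}
Let $b^n_t(X)$ and $b_t(X)$, $t\in[0,8]$, be vector fields on $\T^2$, holomorphic in $X$ on a complex neighborhood of $G$, real for real $X$, and uniformly bounded in $H^5$. Suppose that $\int_0^t(b^n_r-b_r)\dif r\to0$ in $C^1$, uniformly in $t$ and in real $X$. Then the flow maps converge in $C^2(G\times\T^2)$, uniformly in $t$.
\end{lemma}
\begin{proof}
Let $x_r$ be a trajectory of $b$. Integration by parts in time shows that $\int_0^t(b^n_r-b_r)(x_r)\dif r\to0$ uniformly, so the flows converge uniformly by Gr\"onwall's inequality. Cauchy's estimates, the embedding $H^5\subset C^3$ and the variational equations bound them in $C^3$, jointly in $(X,x)$, on a smaller real neighborhood. Interpolation completes the proof.
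\end{proof}

\subsection{Random shears}
Let $a^1=(0,1)$ and $a^2=(1,1)$. For $A\geq1$ define
\[
\Sigma^j_z(x)=x+A(a^j)^\perp\sin(a^j\cdot x+z),\qquad z\in\T,\quad j=1,2.
\]
Negative-regularity mixing for such maps is known \cite{BCZG23,BFPS24}. We need a small contraction factor in one step, which can be computed directly.

\begin{lemma}\label{lem:shears}
If $z,z'$ are independent and uniform on $\T$, then for all $\theta\in H_0^{-\delta}$,
\[
\E\|(\Sigma^2_{z'}\circ\Sigma^1_z)_*\theta\|^2_{H^{-\delta}}\leq CA^{-2\delta}\|\theta\|_{H^{-\delta}}^2.
\]
\end{lemma}
\begin{proof}
Let $J_j$ be the Bessel functions, and let $\jmath$ be an integer-valued random variable with $\P(\jmath=j)=J_j(x)^2$. Its characteristic function is $J_0(2x\sin(s/2))$, and $\E\jmath^2=x^2/2$. Esseen's inequality \cite{Ess66} and the bound $|J_0(y)|\leq C|y|^{-1/2}$ give, for $r\geq1$ and $b\in\R$,
\[
\P(|b+\jmath|\leq r)\leq Cr\int_{|s|\leq1/r}|J_0(2x\sin(s/2))|\dif s\leq C(r/|x|)^{1/2}.
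\]
With $\langle b\rangle=\max\{1,|b|\}$, it follows that $\E\langle b+\jmath\rangle^{-\alpha}\leq C\langle x\rangle^{-\alpha}$ for $0<\alpha<1/2$. For $\alpha<1/4$ this improves to
\begin{equation}\label{eq:bessel}
\E\langle b+\jmath\rangle^{-\alpha}\leq C\max\{1,|b|,|x|\}^{-\alpha}.
\end{equation}
Indeed, if $|b|>\langle x\rangle$, then the event $|\jmath|\leq|b|/2$ contributes at most $C|b|^{-\alpha}$. By the Cauchy--Schwarz and Chebyshev inequalities, its complement contributes at most $C\langle x\rangle^{1-\alpha}/|b|\leq C|b|^{-\alpha}$.

Next, $(\Sigma^i_z)_*e_k=\sum_jJ_j(-A\,a^i\times k)e^{ijz}e_{k+ja^i}$. By orthogonality in $z$ and $z'$, the expectation in the lemma equals $\sum_k|\theta_k|^2\,\E|k''|^{-2\delta}$, where $k''\neq0$ is obtained from $k$ by two random steps. In the coordinates $m=a^1\times k$ and $n=a^2\times k$, these are
\[
n'=n+\jmath\quad(\text{with }x=Am),\qquad m'=m-\jmath'\quad(\text{with }x=An').
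\]
We have $|k|\asymp\max\{|m|,|n|\}$ and $|k''|\geq\langle m'\rangle$. Two applications of \eqref{eq:bessel} give
\[
\E\big[|k''|^{-2\delta};\,n'\neq0\big]\leq CA^{-2\delta}\,\E\langle n'\rangle^{-2\delta}\leq C(A|k|)^{-2\delta}.
\]
The event $n'=0$ requires $m\neq0$. Its probability is then at most
\[
\E\langle n'\rangle^{-4\delta}\leq C\max\{|n|,A|m|\}^{-4\delta}\leq C(A|k|)^{-2\delta}.\qedhere
\]
\end{proof}

We fix $A$ once and for all so that $CA^{-2\delta}\leq\beta\coloneqq1/32$.

\section{Setup and abstract results}
\subsection{Diffeomorphisms driven by an expanding variable}
Let $E$ be a real Hilbert space, let $N\geq2$ be an integer, and set $J=[2\pi-\frac12,2\pi+\frac12]$. Define
\[
\cD=\{X=(z,\tau,\vartheta,\eta)\in\T\times\R\times\T\times E:\ |\tau|\leq\tfrac12,\ \|\eta\|\leq\tfrac14\},
\qquad\Psi(X)=\Sigma^2_{Nz+\vartheta}\circ\Sigma^1_z.
\]
The angle $z$ will be expanded, the clock $\tau$ and the phase $\vartheta$ are neutral, and $\eta$ is contracted. For each starting time $t\geq0$ and duration $T\in J$, suppose we are given a map $S_{t,T}$ on $\cD$ and area-preserving diffeomorphisms $\Phi_{t,T}(X)$ of $\T^2$.

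\begin{assumption}[Expanding base]\label{ass:base}
There are linear maps $\Theta_T$ on $E$ with $\|\Theta_T\|\leq\frac12$ such that
\[
\|S_{t,T}(X)-(N^2z,\ \tau+T-2\pi,\ \vartheta,\ \Theta_T\eta)\|_{C^1(\cD)}\leq\eps.
\]
\end{assumption}

\begin{assumption}[Stirring]\label{ass:fiber}
The maps $(X,x)\mapsto\Phi_{t,T}(X)(x)$ are $C^2$, with first and second derivatives bounded by a constant $K_*\geq1$. There is a set $\cB\subset\N_0$ of bad times such that
\[
\|\Phi_{t,T}-\Psi\|_{C^2(\cD\times\T^2)}\leq\eps\qquad\text{whenever }\lfloor t\rfloor\notin\cB.
\]
\end{assumption}

The bad times will account for large fluctuations of the molecular diffusion. Given $\sigma>0$, a \emph{standard curve} is a $C^1$ graph
\[
\Gamma(z)=(z,\tau(z),\vartheta(z),\eta(z))\in\cD,\qquad z\in I,
\]
over an interval with $\pi\leq|I|\leq2\pi$, such that $|\tau'|,|\vartheta'|,\|\eta'\|\leq\sigma$.

\subsection{Statement of the abstract results}
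\begin{theorem}[Expansion replaces noise]\label{thm:expanding}
There are $\sigma\in(0,1/100)$, $N$ and $\eps>0$, depending only on $A$, for which Assumptions \ref{ass:base} and \ref{ass:fiber} imply the following. On every standard curve there are piecewise constant times $0=t_0<t_1<\cdots$, depending only on $S$ and $\Gamma$, with $T_n=t_{n+1}-t_n\in J$, such that the points
\[
X_0=\Gamma(z),\qquad X_{n+1}=S_{t_n,T_n}(X_n)
\]
remain in $\cD$. The maps $F_n=\Phi_{t_{n-1},T_{n-1}}(X_{n-1})\circ\dots\circ\Phi_{t_0,T_0}(X_0)$ satisfy
\[
\int_I\|F_n(z)_*\theta\|^2_{H^{-\delta}}\dif z\leq2\pi\,2^{-n}M_*^{\#(\cB\cap[0,7n])}\|\theta\|_{H^{-\delta}}^2,\qquad\theta\in H_0^{-\delta},
\]
where $M_*$ depends only on $A$ and $K_*$.
\end{theorem}

For the second result, let the circle act on $\C^m$ by $y_j\mapsto e^{in_j\alpha}y_j$, with integer \emph{weights} $n_j$ such that $n_1=0$ and $n_2=n_3=1$. Let $Y$ be a smooth equivariant vector field on an invariant open subset of $\{y_3\neq0\}$. Let $\cK$ be a compact set from which its flow $Y^T$ exists for $T\in[0,8]$. The first two coordinates define a velocity field
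\[
U(y)=\BS(y_1e_{a^1}+y_2e_{a^2}+\text{c.c.}).
\]
Write $\psi^T_y$ for the time-$T$ flow map of the time-dependent field $U(Y^t(y))$.

\begin{theorem}[Realization with particles]\label{thm:realization}
For every $\eps>0$ there are a real Hilbert space $E_0$, a number $V>0$, a smooth area-preserving diffeomorphism $h$, a smooth force $f_*$ and smooth diffeomorphisms $\cX_t\colon\C^m\times E_0\to H^4_0$, $t\geq0$, with the following properties. Set
\[
h_t(x)=h(x+Vt\mathbf e),\qquad G=\cK\times\{\|\eta\|\leq1\}.
\]
Let $(f,\bar u)$ be sufficiently close to $(f_*,V\mathbf e)$, and let $u$ solve \eqref{eq:NS} with mean $\bar u$ and vorticity $\cX_t(X)$ at time $t$, where $X=(y,\eta)$. Write its vorticity at time $t+T$ as $\cX_{t+T}(S_{t,T}(X))$, and its flow map from $t$ to $t+T$ as $h_{t+T}\circ\Phi_{t,T}(X)\circ h_t^{-1}$. Then for all $t\geq0$ and $T\in[1,8]$,
\begin{equation}\label{eq:realization}
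\|S_{t,T}(y,\eta)-(Y^T(y),\Theta_T\eta)\|_{C^1(G)}\leq\eps,\qquad\|\Phi_{t,T}(y,\eta)-\psi^T_y\|_{C^2(G\times\T^2)}\leq\eps,
\end{equation}
where $\Theta_T$ is linear and $\|\Theta_T\|\leq e^{-T}$. Moreover, on $[t,t+8]$ the velocity is holomorphic in $X$ on a complex neighborhood of $G$, and bounded there in $H^5$, uniformly in $t$, $f$ and $\bar u$.
\end{theorem}

\section{Proof of Theorem \ref{thm:expanding}}
We choose $\sigma$ small in terms of $A$, then $N$ large, and then $\eps$ small. Constants $C_A$ depend only on $A$.

\smallskip\noindent\textbf{Step 1} (subdivision).
Given a standard curve at time $t$, let $z_*$ be the left endpoint of $I$ and set $T=2\pi-\tau(z_*)\in J$. The first component $z^+$ of $S_{t,T}\circ\Gamma$, lifted to $\R$, satisfies
\begin{equation}\label{eq:expansion}
N^2/2\leq\dif z^+/\!\dif z\leq2N^2.
\end{equation}
The other components have derivatives at most $\sigma+C\eps$, and they obey $|\tau|\leq2\pi\sigma+\eps$ and $\|\eta\|\leq\frac18+\eps$. The image is therefore a graph in $\cD$, with slopes at most $\sigma$, over an interval of length at least $\pi$. Cut it into standard curves, the \emph{children} of $\Gamma$, and attach them to the time $t+T$. Iteration defines the times $t_n$ and a tree of curves. A step is \emph{bad} if it starts at a time $t$ with $\lfloor t\rfloor\in\cB$, and \emph{good} otherwise.

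\smallskip\noindent\textbf{Step 2} (dependence of the past on the future).
On a curve of generation $n$, regard $F_n$ as a family $F(z)$ indexed by that curve's own parameter, and put
\[
Z(z)=(\partial_zF)\circ F^{-1},\qquad H=\sup_z\|Z(z)\|_{C^1}.
\]
In generation zero, $H=0$. If $\Phi=\Phi_{t,T}(\Gamma(z))$ and $F^+=\Phi\circ F$, then
\[
(\partial_zF^+)\circ(F^+)^{-1}=(\partial_z\Phi+\nabla\Phi\,Z)\circ\Phi^{-1}.
\]
Area preservation gives $\|\nabla\Phi^{-1}\|_{L^\infty}=\|\nabla\Phi\|_{L^\infty}$. In a good step, the first two spatial derivatives of $\Phi$ are bounded by $C_A$, and $\|\partial_z\Phi\|_{C^1}\leq C_AN$. Passing to the parameter $z^+$, we find for each child
\[
H^+\leq2N^{-2}C_A(N+H)\leq\max\{\sigma,H/2\}.
\]
In a bad step, $H^+\leq C(K_*)(1+H)$. Thus the integer $\lceil\log_2\max\{1,H/\sigma\}\rceil$ rises by a bounded amount in a bad step. In a good step it drops by at least one, or stays at zero.

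Call a step \emph{regular} if it is good and $H\leq\sigma$. Successive starting times have distinct integer parts. Hence, along any branch, the number of irregular steps among the first $n$ is at most
\begin{equation}\label{eq:irregular}
C(A,K_*)\,\#(\cB\cap[0,7n]).
\end{equation}

\smallskip\noindent\textbf{Step 3} (contraction in a regular step).
Fix $z_0\in I$ and let $\vartheta_0=\vartheta(z_0)$. We have $F(z)=g_z\circ F(z_0)$, where $g_z$ is the flow of $Z$ from $z_0$ to $z$, so $\|g_z-\mathrm{id}\|_{C^1}\leq C\sigma$. Also $|\vartheta(z)-\vartheta_0|\leq2\pi\sigma$. Whenever $|z'-z|\leq2\pi/N$, the map
\[
\Phi_{t,T}(\Gamma(z))\circ g_z\circ\big(\Sigma^2_{Nz+\vartheta_0}\circ\Sigma^1_{z'}\big)^{-1}
\]
therefore has Lipschitz constant at most $1+C_A(\sigma+\eps+N^{-1})\leq2$. By \eqref{eq:comp},
\[
\|F^+(z)_*\theta\|_{H^{-\delta}}^2\leq2\big\|(\Sigma^2_{Nz+\vartheta_0}\circ\Sigma^1_{z'})_*F(z_0)_*\theta\big\|_{H^{-\delta}}^2.
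\]
Divide $\T$ into $N$ equal cells. If $z$ is uniform on $\T$ and $z'$ is uniform in the cell containing $z$, then $z'$ and $Nz+\vartheta_0$ are independent and uniform. Since $|I|\leq2\pi$, Lemma \ref{lem:shears} gives
\[
\int_I\|F^+(z)_*\theta\|^2_{H^{-\delta}}\dif z\leq4\pi\beta\|F(z_0)_*\theta\|_{H^{-\delta}}^2.
\]
Averaging over $z_0\in I$ and using $|I|\geq\pi$, we obtain
\begin{equation}\label{eq:onestep}
\int_I\|F^+(z)_*\theta\|^2_{H^{-\delta}}\dif z\leq4\beta\int_I\|F(z)_*\theta\|^2_{H^{-\delta}}\dif z.
\end{equation}
In an irregular step the same inequality holds with $K_*$ in place of $4\beta$, by \eqref{eq:comp}.

\smallskip\noindent\textbf{Step 4} (summation).
Let $\iota(\Gamma)$ be the number of irregular steps leading to $\Gamma$, and set
\[
Q_n=\sum_{\Gamma\text{ of generation }n}\Big(\frac{4\beta}{K_*}\Big)^{\iota(\Gamma)}\int_{I(\Gamma)}\|F(z)_*\theta\|_{H^{-\delta}}^2\dif z.
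\]
By \eqref{eq:expansion} and \eqref{eq:onestep}, $Q_{n+1}\leq8\beta N^2Q_n$, while $Q_0\leq2\pi\|\theta\|^2_{H^{-\delta}}$. Returning to the original parameter contributes a factor at most $(2/N^2)^n$. Since $16\beta=1/2$, the theorem follows from \eqref{eq:irregular}.\qed

\section{Proof of Theorem \ref{thm:realization}}\label{sec:realization}
Write $B(\omega,\omega')=\BS\omega\cdot\nabla\omega'$, and for a smooth mean-zero function $\phi$ set
\[
T_\phi=B(\phi,\cdot),\qquad K_\phi=B(\cdot,\phi),\qquad\cA_\phi=T_\phi+K_\phi.
\]
The operators $T_\phi$ and $K_\phi$ have orders $1$ and $-1$, and
\[
\cA_{e_k}e_p=c(k,p)e_{k+p},\qquad c(k,p)=(k\times p)(|k|^{-2}-|p|^{-2}).
\]
We pass from $Y$ to \eqref{eq:NS} through two intermediate equations:
\begin{align}
\partial_t\xi&=\Delta\xi+M\xi-\Pi B(\xi,\xi),\qquad\xi=\Pi\xi,\label{eq:G}\\
\partial_t\xi&=\Delta\xi-L_\phi\xi-B(\xi,\xi).\label{eq:L}
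\end{align}
Here $\Pi$ projects onto a finite set of modes $P=-P$. The operator $M$ on $\Pi H^4_0$ is \emph{admissible}, meaning that it preserves real functions, commutes with $\partial_1$ and has zero diagonal. The operator $L_\phi$ is defined in \eqref{eq:Ldef}. In both equations, particles move with velocity $\BS\xi$.

Each parameter is fixed before the next one is chosen. In each limit we prove uniform convergence for initial data in a complex neighborhood, treating $\xi_p$ and $\xi_{-p}$ as independent variables. The equations are polynomial, so their bounded solutions are holomorphic in the data. Cauchy's estimates and Lemma \ref{lem:flows} then give convergence in the norms of \eqref{eq:realization}.

\subsection{A Galerkin system}\label{ss:galerkin}
\textbf{Step 1} (reduction to products).
On a compact invariant neighborhood of the trajectories from $\cK$, approximate $Y/|y_3|^2$ in $C^3$ by a polynomial in $(y,\bar y)$. Average over the circle and multiply by $|y_3|^2$. This changes $Y^T$ and $\psi^T$ arbitrarily little in $C^2$. We may thus assume that $Y_j$ is a linear combination of monomials of weight $n_j$, each divisible by $y_3\bar y_3$. Here $\bar y_j$ has weight $-n_j$.

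Evaluate each monomial by starting from $y_3$, multiplying first by the factors of weight zero and then by the others. No multiplication has two factors of weight zero. For each multiplication introduce three variables: two \emph{copies}, which hold its factors, and a \emph{product}. We obtain a finite list of weighted variables $x_i$ and polynomials $\mathcal N_i$. For a copy, $\mathcal N_i$ is some $y_j$, some $\bar y_j$, or an earlier product. For a product, $\mathcal N_i=x_{i-2}x_{i-1}$.

The triangular system $x=\mathcal N(y,x)$ has a polynomial solution $x^*(y)$, and
\[
Y_j(y)=\ell_j(x^*(y)),
\]
where $\ell_j$ is a linear form in the products of weight $n_j$.

\smallskip\noindent\textbf{Step 2} (wavevectors).
Assign a wavevector $q^i$ to each $x_i$ and two wavevectors $a^j,b^j$ to each $y_j$. The vectors $a^1,a^2$ are already fixed. Every other one has the form $(n,Rr)$, where $n$ is the weight of its variable, the \emph{height} $r$ is a positive integer, and $R$ is a large integer.

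The height of a product is the sum of the heights of its two copies. We choose the remaining heights so that all heights are distinct, there is no other relation $r+r'=r''$, and $q^{i-2}\times q^{i-1}\neq0$ for each product. This only requires avoiding finitely many hyperplanes.

Let $P^+$ be the set of these vectors and let $P=P^+\cup(-P^+)$. For $R\geq3$, the only triples in $P$ with sum zero come from the relations $q^i=q^{i-2}+q^{i-1}$. For large $R$, the coefficients $c_i=c(q^{i-2},q^{i-1})$ of the products are nonzero and bounded.

\smallskip\noindent\textbf{Step 3} (the equations).
Put $\epsilon=R^{-6}$. Define variables $x_i,\alpha_j,\beta_j$ by
\begin{gather*}
\xi_{q^i}=\epsilon x_i\ \ \text{(copies)},\qquad\xi_{q^i}=-c_i\epsilon^2|q^i|^{-2}x_i\ \ \text{(products)},\\
\xi_{a^j}=\alpha_j\ \ (j\leq2),\qquad\xi_{a^j}=\epsilon\alpha_j\ \ (j\geq3),\qquad\xi_{b^j}=\epsilon\beta_j.
\end{gather*}
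Also set
\[
y_j=\frac{|b^j|^2\alpha_j+|a^j|^2\beta_j}{|a^j|^2+|b^j|^2},\qquad d_j=|a^j|^2(\beta_j-\alpha_j).
\]
There is an admissible $M$ for which \eqref{eq:G} reads
\begin{gather*}
\dot x_i=|q^i|^2(\mathcal N_i(y,x)-x_i)+O(\epsilon^2|x|^2),\\
\dot\alpha_j=|a^j|^2(\beta_j-\alpha_j),\qquad\dot\beta_j=|b^j|^2(\alpha_j-\beta_j)+\big(1+|b^j|^2/|a^j|^2\big)\ell_j(x).
\end{gather*}
Indeed, the diagonal terms come from $\Delta$, and the terms $x_{i-2}x_{i-1}$ come from $B$. Every other linear term couples distinct modes with the same first coordinate. The error term is the reaction of each product on its two copies. The last two equations are equivalent to
\[
\dot y_j=\ell_j(x),\qquad\dot d_j=(|a^j|^2+|b^j|^2)(\ell_j(x)-d_j).
\]
Append the $d_j$ to the list of the $x_i$, with $\mathcal N=\ell_j$. Every variable in the list then relaxes, at a rate at least $R^2$, toward a polynomial in $y,\bar y$ and the earlier variables. These polynomials do not depend on $R$.

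\smallskip\noindent\textbf{Step 4} (the limit $R\to\infty$).
Use $(y,\eta')$, with $\eta'=x-x^*(y)$, as a polynomial chart on $\Pi H^4_0$. Take data in a small complex neighborhood of $\cK\times\{|\eta'|\leq1\}$ from which the flow of $Y$ exists up to time $8$. As long as $y$ stays bounded, induction on $i$ and a continuity argument bound $x$ uniformly in $R$. Hence $\dot y$ is bounded, and
\[
\dot\eta'_i=-\lambda_i\eta'_i+\lambda_i\,O\big(\max_{i'<i}|\eta'_{i'}|\big)+O(1),\qquad\lambda_i\geq R^2.
\]
A second induction gives $|\eta'(t)|\leq C(e^{-R^2t/2}+R^{-2})$. So $\int|\dot y-Y(y)|\dif t\leq CR^{-2}$. By Gr\"onwall's inequality, the solution exists on $[0,8]$ and $y(t)=Y^t(y(0))+O(R^{-2})$.

Finally, $\alpha_j=y_j+O(R^{-2})$, and the modes other than $\pm a^1,\pm a^2$ have total $H^4$ norm $O(\epsilon R^4)$. Thus $\BS\xi=U(y)+O(R^{-2})$ in $H^5$. For large $R$, equation \eqref{eq:G} therefore satisfies \eqref{eq:realization} with $\Theta_T=0$ and with an arbitrarily small error.

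\subsection{Choice of the linear operator}
Define $\{\phi,\phi'\}$ by $[T_\phi,T_{\phi'}]=T_{\{\phi,\phi'\}}$. Explicitly,
\[
\{e_k,e_l\}=\frac{(k\times l)|k+l|^2}{|k|^2|l|^2}\,e_{k+l}.
\]
The operator $\cR(\phi,\phi')=[\cA_\phi,\cA_{\phi'}]-\cA_{\{\phi,\phi'\}}$ is bounded on every $H^\alpha_0$, because the terms containing only transport operators cancel. For a bounded operator $Q$, let $\langle Q\rangle=\frac1{2\pi}\int_0^{2\pi}e^{r\partial_1}Qe^{-r\partial_1}\dif r$. For smooth real $\phi$, set
\begin{equation}\label{eq:Ldef}
L_\phi=\tfrac12\langle\cR(\phi,\partial_1\phi)\rangle=\tfrac12\sum_{k_1+l_1=0}il_1\phi_k\phi_l\,\cR(e_k,e_l).
\end{equation}

We need the matrix elements of $\cR$. First, $\cR(e_k,e_{-k})e_p=d_k(p)e_p$, where
\[
d_k(p)=(k\times p)^2\big(|k|^{-2}-|p|^{-2}\big)\big(|k-p|^{-2}-|k+p|^{-2}\big)
\]
and $d_{\pm p}(p)=0$. This is odd in $p$, homogeneous of degree zero in $(k,p)$, and bounded by $1$. Next, if $k+l=s\neq0$, then $\cR(e_k,e_l)e_p=\varrho_s(k,p)e_{p+s}$, where, away from the zeros of the denominators,
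\[
\varrho_s(k,p)=c(k,p+l)c(l,p)-c(l,p+k)c(k,p)-\frac{(k\times l)|s|^2}{|k|^2|l|^2}\,c(s,p).
\]

\begin{lemma}\label{lem:independent}
As rational functions of $k$, the $d_k(p)$, with $p\in\Z^2\setminus\{0\}$ taken modulo sign, are linearly independent modulo functions whose denominator is a power of $|k|^2$. For fixed $s\neq0$, the $\varrho_s(k,p)$, with $p\in\Z^2\setminus\{0,-s\}$, are linearly independent.
\end{lemma}
\begin{proof}
Extend the dot and cross products bilinearly to $\C^2$, and let $\mathbf i=(1,i)$. On the complex line $k=-p+\varsigma\mathbf i$, the polynomial $|k+p|^2$ vanishes identically, whereas $|k+p'|^2$ does not for any real $p'\neq p$. Multiply a linear relation by $|k+p|^2$ and restrict it to this line.

For the first family, only $d_k(p)$ survives. It contributes $-\varsigma^2(\mathbf i\times p)^2(|k|^{-2}-|p|^{-2})\not\equiv0$, so its coefficient vanishes.

For the second family, denote the coefficients by $\alpha_{p'}$ and put $q=p+s$. Only the second term of $\varrho_s(k,p)$ and the first term of $\varrho_s(k,-q)$ survive. Since $l=q-\varsigma\mathbf i$, we obtain
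\[
\varsigma^2(\mathbf i\times p)(q\times\mathbf i)\Big[\alpha_p\big(|k|^{-2}-|p|^{-2}\big)-\alpha_{-q}\big(|l|^{-2}-|q|^{-2}\big)\Big]=0.
\]
The prefactor is not identically zero. The functions $|k|^{-2}$ and $|l|^{-2}$ have their only poles at $\varsigma=(p_1-ip_2)/2$ and $\varsigma=(q_1-iq_2)/2$, respectively. These points are distinct, so $\alpha_p=0$.
\end{proof}

The $d_k$ will enter $L_\phi$ with coefficients of one sign. The next lemma shows that this is no restriction on $P$.

\begin{lemma}\label{lem:positive}
For large $R$ there are $k^1,\dots,k^{j_0}\in\Z^2$, with distinct positive first coordinates, such that the origin is interior to the convex hull of the vectors $(d_{k^j}(p))_{p\in P^+}$.
\end{lemma}
\begin{proof}
Let $R\to\infty$. Locally uniformly in the half-plane $k_1>0$,
\[
d_{Rk}((n,Rr))\to d_k((0,r)),\qquad R\,d_{Rk}(a^1)\to-\frac{4k_1^2k_2}{|k|^4},\qquad R\,d_{Rk}(a^2)\to-\frac{2(k_1-k_2)^2(k_1+k_2)}{|k|^4}.
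\]
Suppose that a linear combination of these limits is nonnegative on the half-plane. As $k_1\to0$, for all but finitely many $k_2$, the last limit tends to $-2/k_2$ and the others tend to zero. Since $k_2$ can have either sign, the last coefficient vanishes. What remains is odd in $k_2$, and so is identically zero. The heights are distinct, so by Lemma \ref{lem:independent} all coefficients vanish.

By the separation theorem, the origin is interior to the convex hull of finitely many values of the limiting vector. This property is stable under small perturbations, and under multiplying coordinates by positive numbers. Perturb the corresponding points $k$ so that their first coordinates are distinct, and round $Rk$ to the lattice.
\end{proof}

We now fix $R$ large enough for both Subsection \ref{ss:galerkin} and Lemma \ref{lem:positive}.

\begin{proposition}\label{prop:operator}
There are smooth real mean-zero functions $\phi^0,\phi^1$ such that, for every $\Lambda>0$, the function $\phi=\Lambda^{1/2}\phi^0+\Lambda^{-1/2}\phi^1$ satisfies
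\[
-L_\phi=i\Lambda\varpi+M'-\Lambda^{-1}L_{\phi^1},
\]
where:
\begin{enumerate}
\item[(a)] $\varpi$ is a bounded, odd, real Fourier multiplier that vanishes on $P$, and its values at the nonzero modes outside $P$, taken modulo sign, are linearly independent over $\Z$;
\item[(b)] $M'$ is a finite sum of bounded weighted shifts $e_p\mapsto m_s(p)e_{p+s}$ with $s\neq0$, and $\Pi M'\Pi=M$.
\end{enumerate}
\end{proposition}
\begin{proof}
Extend the list in Lemma \ref{lem:positive} by $k^j=(j+j_1,2^j)$ for $j>j_0$, with $j_1$ so large that all first coordinates are distinct. A nonzero polynomial vanishes at only finitely many $k^j$. Hence linearly independent rational functions remain independent on every tail of this sequence. For positive numbers $t_j$, put
\[
\phi^0=\sum_j(t_j/k_1^j)^{1/2}(e_{k^j}+e_{-k^j}).
\]
In \eqref{eq:Ldef} only pairs with $l=-k$ contribute. So $-L_{\phi^0}=i\varpi$, with $\varpi(p)=\sum_jt_jd_{k^j}(p)$.

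Choose the $t_j$ with $j>j_0$ independently and uniformly in $(0,\epsilon_0e^{-|k^j|})$. Then $\phi^0$ is smooth. By Lemma \ref{lem:positive}, the vectors $(d_{k^j}(p))_{p\in P^+}$, $j\leq j_0$, span $\R^{P^+}$ and satisfy a linear relation with strictly positive coefficients. For small $\epsilon_0$ we can therefore choose $t_1,\dots,t_{j_0}>0$ so that $\varpi=0$ on $P$, as affine functions of the vector $\big(\sum_{j>j_0}t_jd_{k^j}(p)\big)_{p\in P^+}$.

Consider a nontrivial integer combination $\sum_pm_p\varpi(p)$ over modes outside $P$, modulo sign. It is an affine function of $(t_j)_{j>j_0}$, and the coefficient of $t_j$ has the form
\[
\sum_pm_pd_{k^j}(p)-\sum_{p\in P^+}c_pd_{k^j}(p),
\]
with $c_p$ independent of $j$. By Lemma \ref{lem:independent}, this coefficient is nonzero for some $j$. So the combination is almost surely nonzero. There are countably many combinations, and we fix a choice of the $t_j$ for which (a) holds.

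Let $\phi^1$ be a real trigonometric polynomial supported on modes $\pm(s-k^j)$, where $s=(0,s_2)$ and $s_2>0$. The cross term in \eqref{eq:Ldef} is
\[
M'=\sum_{s,j}ik_1^j\,\phi^0_{k^j}\,\phi^1_{s-k^j}\,\cR(e_{k^j},e_{s-k^j})+\text{c.c.},
\]
where the conjugate terms shift by $-s$. For each $s$, Lemma \ref{lem:independent} shows that finitely many of the vectors $(\varrho_s(k^j,p))_{p\in P\cap(P-s)}$ span $\C^{P\cap(P-s)}$. The coefficients $\phi^1_{s-k^j}$ are free, so we can match all entries of $M$ that shift by $s$. The entries that shift by $-s$ then match by reality, and an admissible $M$ has no other entries.
\end{proof}

\subsection{Resonant averaging}\label{ss:averaging}
We let $\Lambda\to\infty$ in \eqref{eq:L}. Set
\[
E_0=\{\eta'\}\times(1-\Pi)H^4_0,
\]
and let $\cX\colon\C^m\times E_0\to H^4_0$ be the chart of Subsection \ref{ss:galerkin}, extended by the identity on the second factor.

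The group $\mathcal E_r=e^{ir\varpi}$ is unitary on every $H_0^\alpha$ and commutes with $\Delta$. Writing $\xi=\mathcal E_{\Lambda t}\zeta$, we obtain
\begin{gather*}
\partial_t\zeta=\Delta\zeta+\mathcal G(\Lambda t,\zeta)+O(\Lambda^{-1})\zeta,\\
\mathcal G(r,\zeta)=\mathcal E_{-r}\big[M'\mathcal E_r\zeta-B(\mathcal E_r\zeta,\mathcal E_r\zeta)\big].
\end{gather*}
The linear terms of $\mathcal G$ oscillate with frequencies $\varpi(p)-\varpi(p+s)$, where $s\neq0$. The quadratic terms oscillate with frequencies $\varpi(p)+\varpi(q)-\varpi(p+q)$, where $p\times q\neq0$. By Proposition \ref{prop:operator}(a), such a frequency vanishes exactly when all the modes involved belong to $P$. The nonoscillating part of $\mathcal G$ is therefore
\[
\bar{\mathcal G}(\zeta)=M\Pi\zeta-\Pi B(\Pi\zeta,\Pi\zeta).
\]
Let $\bar\zeta$ solve $\partial_t\bar\zeta=\Delta\bar\zeta+\bar{\mathcal G}(\bar\zeta)$ with the same data. It is the sum of a solution of \eqref{eq:G} and of $e^{t\Delta}(1-\Pi)\xi_0$. In particular it is bounded in $H^4$, and it is bounded in $C^1([t_*,8];H^5)$ for each $t_*>0$.

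We claim that, uniformly in $t\leq8$ and in the data,
\begin{equation}\label{eq:consistency}
\int_0^te^{(t-r)\Delta}\big[\mathcal G(\Lambda r,\bar\zeta_r)-\bar{\mathcal G}(\bar\zeta_r)\big]\dif r\longrightarrow0\quad\text{in }H^4.
\end{equation}
The maps $\mathcal G(r,\cdot)\colon H^4\to H^3$ are Lipschitz on bounded sets, uniformly in $r$, and $\|e^{t\Delta}\|_{H^3\to H^4}\leq Ct^{-1/2}$. So times within $t_*$ of the endpoints contribute $O(t_*^{1/2})$. For the other times, the $H^5$ bound lets us replace $\bar\zeta$ by a fixed Fourier truncation, with a uniformly small error. What remains is a finite sum of integrals with nonzero frequencies proportional to $\Lambda$ and with $C^1$ amplitudes. Each is $O(\Lambda^{-1})$, which proves \eqref{eq:consistency}.

As long as $\|\zeta-\bar\zeta\|_{H^4}\leq1$, Duhamel's formula now gives
\[
\|\zeta_t-\bar\zeta_t\|_{H^4}\leq o(1)+C\int_0^t(t-r)^{-1/2}\|\zeta_r-\bar\zeta_r\|_{H^4}\dif r.
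\]
Hence $\zeta-\bar\zeta\to0$ in $H^4$, uniformly on $[0,8]$. Since $\varpi=0$ on $P$,
\[
\xi_t=\Pi\bar\zeta_t+e^{t(\Delta+i\Lambda\varpi)}(1-\Pi)\xi_0+o(1).
\]
The time integral of the velocity of the second term tends to zero in $H^4$, uniformly in the data. Indeed, its high modes are uniformly small, and each of the others is $O(\Lambda^{-1})$ because $\varpi\neq0$ off $P$. Lemma \ref{lem:flows} therefore applies. For large $\Lambda$, equation \eqref{eq:L} satisfies \eqref{eq:realization} in the chart $\cX$, with arbitrarily small additional error and with
\[
\Theta_T=0\oplus e^{T(\Delta+i\Lambda\varpi)}.
\]
We fix such a $\Lambda$, and with it $\phi$.

\subsection{The steady background}
Let $h=h_{(\mu)}$ be the time-$\mu$ flow map of $\BS\phi$, and write $\cH g=g\circ h$. For small $\mu>0$ set
\[
V=\mu^{-2},\qquad u_*=V(\partial_1h)\circ h^{-1}.
\]
This field is divergence-free with mean $V\mathbf e$, and its trajectories are the curves $t\mapsto h(x+Vt\mathbf e)$. Let $f_*$ be the Leray projection of $u_*\cdot\nabla u_*-\Delta u_*$, so that $u_*$ is a steady solution of \eqref{eq:NS}.

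Write the vorticity of $u_*$ as $V\Omega$. Then $\partial_1+T_\Omega=\cH^{-1}\partial_1\cH$. Differentiating in $\mu$, and abbreviating $\phi'=\partial_1\phi$, we find that in $C^\infty$,
\begin{equation}\label{eq:Omega}
\Omega=\mu\phi'+\tfrac12\mu^2\{\phi',\phi\}+O(\mu^3).
\end{equation}
In particular $f_*=O(V^{3/2})$, as asserted in Remark \ref{rem:scope}.

For a solution with force $f_*+f'$, mean $V\mathbf e+\bar u'$ and vorticity $V\Omega+\xi$,
\begin{equation}\label{eq:perturbation}
\partial_t\xi+V(\cH^{-1}\partial_1\cH+K_\Omega)\xi+B(\xi,\xi)=\Delta\xi+\operatorname{curl}f'-\bar u'\cdot\nabla(V\Omega+\xi).
\end{equation}
We put the large linear term into normal form. In the following computation, error terms are measured in operator norm on $H^3_0$, $H_0^4$ and $H^5_0$.

The operator $\Delta_\mu=\cH\Delta\cH^{-1}$ is elliptic and in divergence form, with coefficients that are smooth in $(\mu,x)$. Since $h$ preserves area and orientation,
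\begin{equation}\label{eq:Bmu}
\cH B(\cH^{-1}\xi,\cH^{-1}\xi')=\nabla^\perp\Delta_\mu^{-1}\xi\cdot\nabla\xi'.
\end{equation}
Thus $\cH K_\Omega\cH^{-1}$ is smooth in $\mu$ in operator norm. By \eqref{eq:Omega},
\[
\cH K_\Omega\cH^{-1}=\mu K_{\phi'}+\mu^2\big(\tfrac12K_{\{\phi',\phi\}}+[T_\phi,K_{\phi'}]\big)+O(\mu^3).
\]
Because $K_{\phi'}=[\partial_1,K_\phi]$, conjugation by $e^{\mu K_\phi}$ removes the first-order term:
\begin{gather*}
e^{\mu K_\phi}(\partial_1+\cH K_\Omega\cH^{-1})e^{-\mu K_\phi}=\partial_1+\mu^2Q+O(\mu^3),\\
Q=\tfrac12K_{\{\phi',\phi\}}+[T_\phi,K_{\phi'}]+\tfrac12[K_\phi,K_{\phi'}]=\tfrac12\cR(\phi,\phi')+\tfrac12[\partial_1,[T_\phi,K_\phi]].
\end{gather*}
The last commutator has average zero, so $\langle Q\rangle=L_\phi$. The bounded operator
\[
Q_1=\frac1{2\pi}\int_0^{2\pi}r\,e^{r\partial_1}(Q-L_\phi)e^{-r\partial_1}\dif r
\]
satisfies $[\partial_1,Q_1]=Q-L_\phi$. With $\mathcal J=(1+\mu^2Q_1)e^{\mu K_\phi}=1+O(\mu)$, we conclude that
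\[
V\mathcal J(\partial_1+\cH K_\Omega\cH^{-1})\mathcal J^{-1}=V\partial_1+L_\phi+O(\mu).
\]

Now put $\zeta=e^{Vt\partial_1}\mathcal J\cH\xi$, and define the charts in the theorem by
\[
\cX_t=V\Omega+\cH^{-1}\mathcal J^{-1}e^{-Vt\partial_1}\cX.
\]
Translations are isometries and commute with $\Delta$, $B$ and $L_\phi$. If $f'$ and $\bar u'$ are sufficiently small in terms of $\mu$, then \eqref{eq:perturbation} and \eqref{eq:Bmu} give
\[
\partial_t\zeta=\Delta\zeta-L_\phi\zeta-B(\zeta,\zeta)+\mathcal P_0(t)+\mathcal P_1(t)\zeta+\mathcal P_2(t)(\zeta,\zeta),
\]
where, uniformly in $t\geq0$,
\[
\|\mathcal P_0\|_{H^3}+\|\mathcal P_1\|_{H^5\to H^3}+\|\mathcal P_2\|_{H^4\times H^4\to H^3}\leq C\mu.
\]
Let $\tilde\zeta$ solve \eqref{eq:L} with the same data at the starting time. Over a time interval of length $8$ it is bounded in $L^\infty H^4\cap L^2H^5$. As long as $w=\zeta-\tilde\zeta$ satisfies $\|w\|_{H^4}\leq1$,
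\[
\tfrac12\tfrac{\mathrm d}{\mathrm dt}\|w\|_{H^4}^2+\|w\|_{H^5}^2\leq C\|w\|_{H^4}\|w\|_{H^5}+C\mu\big(1+\|\tilde\zeta\|_{H^5}+\|w\|_{H^5}\big)\|w\|_{H^5}.
\]
Hence $\|w\|_{H^4}\leq C\mu$ on the whole interval, uniformly in the starting time and in the complex data.

Finally, a particle at the position $h_t(x_t)$ moves according to $\dot x_t=b_t(x_t)$, where
\[
b_t=e^{Vt\partial_1}\big[\nabla^\perp\Delta_\mu^{-1}\mathcal J^{-1}e^{-Vt\partial_1}\zeta+(\nabla h)^{-1}\bar u'\big]=\BS\tilde\zeta+O(\mu)\quad\text{in }H^5.
\]
Cauchy's estimates and Lemma \ref{lem:flows} give \eqref{eq:realization} for all sufficiently small $\mu$. The bound on $\zeta$ for complex data gives the last assertion of the theorem.\qed

\section{Mixing with steady forcing}
\subsection{The model}
Fix $\sigma,N,\eps$ from Theorem \ref{thm:expanding}. For $j=1,2,3$, let $\chi_j\geq0$ be a smooth function on $\T$ with integral one, supported in $(j,j+1)$. For $n=1$ and $n=N$, let $g_n\colon\C\to\C$ be smooth, with $g_n(w)=(w/|w|)^n$ when $|w|\geq\frac12$.

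On $\C^6$ take the weights $(0,1,1,0,0,0)$. On $\{y_3y_4\neq0\}$ introduce coordinates by
\begin{gather*}
y_3=\rho_1e^{i\vartheta},\qquad y_4=\rho_2e^{i\tau},\qquad y_5=w_1,\qquad y_6=w_2,\\
y_1=\tfrac12A|a^1|^2\chi_1(\tau)g_1(w_1)+o_1,\qquad y_2=e^{i\vartheta}\big(\tfrac12A|a^2|^2\chi_2(\tau)g_1(w_2)+o_2\big).
\end{gather*}
The circle acts by translating $\vartheta$. For $\lambda>0$, let $Y$ be the equivariant vector field
\begin{gather*}
\dot\tau=1,\qquad\dot\vartheta=0,\qquad\dot\rho_j=\lambda(1-\rho_j),\qquad\dot o_j=-\lambda o_j,\\
\dot w_1=\lambda\chi_2(\tau)(g_N(w_2)-w_1),\qquad\dot w_2=\lambda\chi_1(\tau)(g_N(w_1)-w_2)-\lambda\chi_3(\tau)w_2.
\end{gather*}
Write $w_1=(1+\rho_0)e^{iz}$ and $\eta''=(\rho_0,\rho_1-1,\rho_2-1,w_2,o_1,o_2)$. Let $\cK=\{|\tau|\leq\frac12,\ |\eta''|\leq\frac14\}$.

A trajectory that starts in $\cK$ and runs for a time $T\in J$ passes through three stages, each of which can be solved explicitly.
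\begin{enumerate}
\item On the support of $\chi_1$, the variable $w_1$ is constant and $w_2$ relaxes to $e^{iNz}$.
\item On the support of $\chi_2$, the variable $w_2$ is constant and $w_1$ relaxes to $g_N(w_2)$.
\item On the support of $\chi_3$, the variable $w_2$ relaxes to zero.
\end{enumerate}
Each relaxation leaves an error $O(e^{-\lambda})$, together with its derivatives in the data. Apart from the terms $o_j$, whose time integrals are $O(\lambda^{-1})$, the velocity $U$ equals
\[
A\chi_1(\tau)(a^1)^\perp\sin(a^1\cdot x+z)+A\chi_2(\tau)(a^2)^\perp\sin(a^2\cdot x+\arg w_2+\vartheta).
\]
Here $z$ denotes the initial angle. As $\lambda\to\infty$, therefore, we have in $C^2$, uniformly in $T\in J$,
\[
Y^T(z,\tau,\vartheta,\eta'')\to(N^2z,\tau+T,\vartheta,0),\qquad\psi^T\to\Psi.
\]
Fix $\lambda$ large, and then apply Theorem \ref{thm:realization} with a sufficiently small error. Combine $\eta''$ with the coordinate in $E_0$ into a single variable $\eta\in E$. For all $(f,\bar u)$ near $(f_*,V\mathbf e)$, the resulting maps $S_{t,T}$ and $\Phi_{t,T}$ satisfy Assumptions \ref{ass:base} and \ref{ass:fiber}, with $\eps/2$ in place of $\eps$ and with $\cB=\emptyset$.

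Every orbit starting on a standard curve returns to $\cD$ at intervals shorter than $7$. So all these solutions are bounded in $H^5$, uniformly for $t\geq0$.

\subsection{Proof of Theorem \ref{thm:annealed}}
Let $W$ be a planar Brownian motion, and let $\varphi^W_t$ be the flow of $\mathrm dx=u\dif t+\sqrt{2\kappa}\dif W$. The method of stochastic characteristics gives
\[
\theta^\kappa_t=\E\,(\varphi^W_t)_*\theta_0.
\]
Define $\Phi^W_{t,T}$ from this flow, by the same conjugation with $h_t$ and $h_{t+T}$ as before. The base maps $S_{t,T}$ do not depend on $W$.

From time $t$ on, the stochastic flow is the flow of $u_r(\cdot+\sqrt{2\kappa}(W_r-W_t))$ followed by a translation. The derivatives of $\Phi^W_{t,T}$ therefore obey a bound $K_*$ that is independent of $W$ and $\kappa$. By Lemma \ref{lem:flows}, there is $\eps_1>0$ such that Assumption \ref{ass:fiber} holds for $\Phi^W$ with
\[
\cB=\big\{j\in\N_0:\ \sqrt{2\kappa}\,\operatorname{osc}_{[j,j+8]}W>\eps_1\big\}.
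\]
The events $\{j\in\cB\}$ have a common probability $p_\kappa$, which tends to zero with $\kappa$. They are independent within each residue class modulo $8$. Choose $\kappa_0$ so that $p_\kappa M_*^8\leq\frac13$ for $\kappa\leq\kappa_0$. By H\"older's inequality,
\[
\E\,M_*^{\#(\cB\cap[0,7n])}\leq(1+p_\kappa M_*^8)^{n+1}\leq(4/3)^{n+1}.
\]

Fix a standard curve. At the times of Theorem \ref{thm:expanding} we have $\varphi^W_{t_n}=h_{t_n}\circ F_n\circ h_0^{-1}$. If $t_n\leq t<t_{n+1}$, then $n\geq t/7-1$, and the flow from $t_n$ to $t$ has bounded Lipschitz constant. Jensen's inequality, \eqref{eq:comp} and Theorem \ref{thm:expanding} give
\begin{equation}\label{eq:curve}
\begin{aligned}
\int_I\|\theta_t^\kappa\|^2_{H^{-\delta}}\dif z&\leq C\sum_{n\geq t/7-1}\E\int_I\|F_n(z)_*(h_0^{-1})_*\theta_0\|^2_{H^{-\delta}}\dif z\\
&\leq C(2/3)^{t/7}\|\theta_0\|^2_{H^{-\delta}}.
\end{aligned}
\end{equation}

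It remains to choose the open sets. Let $\mathcal F$ be a small ball around $f_*$. Let $\mathcal U$ be a small ball around the velocity with mean $V\mathbf e$ whose coordinates at time zero are $(z,\tau,\vartheta,\eta)=0$. Let $\mathcal C$ be a small neighborhood, among mean-zero velocities, of the coordinate vector $\partial_z$ at that point.

The mean is constant along any line with direction in $\mathcal C$. The part of such a line inside $\mathcal U$ is a short graph over $z$, with slopes at most $\sigma$ and with $\frac12\leq\mathrm dz/\mathrm dr\leq2$. Extending it by its tangent lines gives a standard curve. The theorem now follows from \eqref{eq:curve}.\qed

\subsection{Proof of Theorem \ref{thm:main}}
Fix $f\in\mathcal F$ and a line with direction in $\mathcal C$. Integrals in $r$ are taken over its intersection with $\mathcal U$. Let $\mathcal T^\kappa_t$ be the solution operator of \eqref{eq:AD} on mean-zero functions. The exponent $\gamma$ may decrease from step to step.

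\smallskip\noindent\textbf{Step 1} (all diffusivities at once).
Since $\sum_k|k|^{-2-2\delta}<\infty$, Theorem \ref{thm:annealed} gives, for $\kappa\leq\kappa_0$,
\begin{equation}\label{eq:HS}
\int\|\mathcal T_t^\kappa\|^2_{H^1\to H^{-1}}\dif r\leq\sum_{k\neq0}|k|^{-2}\int\|\mathcal T^\kappa_te_k\|^2_{H^{-\delta}}\dif r\leq Ce^{-\gamma_0t}.
\end{equation}
For $\kappa>0$ and $\kappa'\geq0$, the energy estimate for the difference of two solutions yields
\[
\|\theta_t^\kappa-\theta_t^{\kappa'}\|_{L^2}^2\leq\frac{(\kappa-\kappa')^2}{2\kappa}\int_0^t\|\nabla\theta^{\kappa'}_s\|_{L^2}^2\dif s.
\]
For $\kappa'>0$ we use the energy identity, and for $\kappa'=0$ the uniform Lipschitz bound on $u$. This gives
\begin{equation}\label{eq:kappa}
\|\mathcal T_t^\kappa-\mathcal T_t^{\kappa'}\|_{L^2\to L^2}\leq\frac{|\kappa-\kappa'|}{2\sqrt{\kappa\kappa'}},\qquad\|\mathcal T^\kappa_t-\mathcal T^0_t\|_{H^1\to L^2}\leq C\sqrt\kappa\,e^{Ct}.
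\end{equation}
For $n\geq1$, set $\epsilon_n=e^{-\gamma_0n/4}$ and
\[
\mathcal I_n=\{0\}\cup\{\kappa_0e^{-j\epsilon_n}:\ j\in\N_0,\ j\epsilon_n\leq C_1n\}.
\]
If $C_1$ is large, then by \eqref{eq:kappa} each $\mathcal T_n^\kappa$ with $\kappa\leq\kappa_0$ lies within $C\epsilon_n$ of some $\mathcal T_n^{\kappa'}$ with $\kappa'\in\mathcal I_n$, as an operator from $H^1$ to $H^{-1}$. Since $\#\mathcal I_n\leq Cn/\epsilon_n$, estimate \eqref{eq:HS} shows that
\[
D_0^2=\sum_{n\geq1}\epsilon_n^{-2}\sum_{\kappa'\in\mathcal I_n}\|\mathcal T_n^{\kappa'}\|_{H^1\to H^{-1}}^2
\]
is integrable in $r$. Thus, for almost every $r$,
\[
\|\mathcal T_n^\kappa\|_{H^1\to H^{-1}}\leq(D_0+C)\epsilon_n\qquad\text{for all }n\geq1\text{ and }\kappa\in[0,\kappa_0].
\]
By stochastic characteristics and \eqref{eq:comp}, the $H^{-1}$ norm grows by a bounded factor over a unit time. For $\kappa\geq\kappa_0$, the $L^2$ norm decays at rate at least $\kappa_0$. This proves (i).

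\smallskip\noindent\textbf{Step 2} (enhanced dissipation).
We may assume $\kappa\leq1$ and $t\geq2$. In any unit time interval, the energy identity provides a time at which the $H^1$ norm is at most $C\kappa^{-1/2}$ times the initial $L^2$ norm. The $H^1$ norm then grows by at most a bounded factor. Applying this to the adjoint equation, we see that evolution over a unit time maps $H^{-1}$ to $L^2$ with norm at most $C\kappa^{-1/2}$.

Split $\theta_0$ at the frequency $e^{\gamma t/2}$. For the low frequencies, use (i) up to time $t-1$ and then this smoothing estimate. For the high frequencies, use smoothing on $[0,1]$ and then the contraction in $L^2$. Together these give
\[
\|\theta_t^\kappa\|_{L^2}\leq C(1+D)\kappa^{-1/2}e^{-\gamma t/2}\|\theta_0\|_{L^2},
\]
which is (ii).

\smallskip\noindent\textbf{Step 3} (the Lagrangian exponent).
Let $O_n=\{x:|\nabla\varphi_n(x)|<e^{\gamma_0n}\}$, and take $\chi\in C_c^\infty(O_n)$ with $0\leq\chi\leq1$. The functions $g^j=(\varphi_n)_*(\chi e_{(j,0)})$ satisfy
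\[
\|g^j\|_{L^2}\leq1,\qquad\limsup_{j\to\infty}j^{-1}\|\nabla g^j\|_{L^2}\leq e^{\gamma_0n},\qquad\big\langle(\varphi_n)_*e_{(j,0)},g^j\big\rangle_{L^2}=\int\chi.
\]
By duality and interpolation, and then taking the supremum over $\chi$,
\[
|O_n|\leq e^{\delta\gamma_0n}\liminf_{j\to\infty}j^\delta\|(\varphi_n)_*e_{(j,0)}\|_{H^{-\delta}}.
\]
Fatou's lemma and Theorem \ref{thm:annealed} with $\kappa=0$ give $\int|O_n|^2\dif r\leq Ce^{-(1-2\delta)\gamma_0n}$. Hence $\sum_n|O_n|<\infty$ for almost every $r$. The Borel--Cantelli lemma gives (iii) along integer times, and the Lipschitz bound on $u$ extends it to all times.

Finally, solutions depend continuously on $u_0$, so the set of initial velocities for which (i)--(iii) hold is Borel.\qed

\end{document}
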